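\documentclass{article}

\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage{enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\CY}{\mathcal{Y}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\Spa}{\mathrm{Sp}_{\mathrm{alg}}}
\newcommand{\Spg}{\mathrm{Sp}_{\mathrm{gt}}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\ol}{\overline}
\newcommand{\dra}{\dashrightarrow}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Fibered Powers, Ultraproducts, and a Uniform Geometric Bombieri--Lang Theorem}
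\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

Manin and Grauert proved that a non-constant curve of genus at least two over a complex function field has finitely many rational points. The geometric Bombieri--Lang conjecture extends this to all dimensions. It predicts that the rational points outside a special set come from finitely many constant subvarieties. For hyperbolic varieties the prediction goes back to Lang \cite{Lang74}.

Xie and Yuan \cite{XY1} gave the conjecture a precise form in characteristic $0$. They proved it for hyperbolic varieties finite over abelian varieties \cite[Thm.~1.2]{XY1}. For an arbitrary variety with hyperbolic fibers, they reduced it to a non-degeneracy conjecture on partial heights \cite[Thm.~1.5]{XY1}. Noguchi \cite{Nog85,Nog92} had treated hyperbolic families which are hyperbolically embedded along the boundary, and \cite{XY1} lists the other classical cases. For finite covers of abelian varieties of trivial trace, the hyperbolicity assumption was removed in \cite{XY2}; see also \cite{BJ}. Gao \cite{Gao} then removed the assumption on the trace.

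Recently OpenAI \cite{OAI} announced a proof of the geometric Lang conjecture, on the subvarieties of a variety of general type, as part of a manuscript on Vojta's conjecture. In this paper we deduce from it a \emph{uniform} geometric Bombieri--Lang theorem for all projective varieties, with the special set taken to be the union of the subvarieties not of general type. The number and the degrees of the constant subvarieties are bounded in terms of the dimension of the variety, its degree, and the gonality of the function field. The bound does not involve the height of the variety, its bad fibers, or any Mordell--Weil rank.

The theorem also holds over function fields of several variables and over some fields which are not finitely generated. Over very general curves, a single bound works for all genera. For varieties without subvarieties of small height, the bound does not depend on the function field. Together with a theorem of Qin and Tian \cite{QT}, our result removes the non-degeneracy conjecture from \cite[Thm.~1.5]{XY1}.

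\subsection{The geometric Bombieri--Lang conjecture}

All fields in this paper have characteristic $0$. Let $X$ be a projective variety over a field $K$. We use two special sets.
\begin{enumerate}[(1)]
\item $\Spa(X)$ is the smallest closed subset of $X$ containing the image of every non-constant rational map from an abelian variety over $\ol K$ to $X_{\ol K}$.
\item $\Spg(X)$ is the union of the closed subvarieties of $X$ which are not of general type. Points count as varieties of general type.
\end{enumerate}
Lang's conjectures predict that these sets are equal. The conjecture of Xie and Yuan uses the first one.

\begin{conj}[{\cite[Conj.~1.1]{XY1}}]\label{conj}
Let $K/k$ be a finitely generated extension with $k$ algebraically closed in $K$. Let $X$ be a projective $K$-variety, put $\Sigma=(X\setminus\Spa(X))(K)$, and let $Z$ be the Zariski closure of $\Sigma$.

Then there exist distinct closed subvarieties $Z_1,\dots,Z_r$ of $Z$, among them all its irreducible components, projective $k$-varieties $T_i$, and birational maps $\rho_i:T_{i,K}\dra Z_i$, such that every point of $\Sigma$ equals $\rho_i(t)$ for some $i$ and some $t\in T_i(k)$ at which $\rho_i$ is defined. If $X_{\ol K}$ has no rational curves, each $\rho_i$ can be chosen to be the normalization of $Z_i$.
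\end{conj}

All our main results depend on the following theorem. Its proof is recent, and we use it as a black box, in the form recorded in \cite[Thm.~3.4]{CFT}.

\begin{thm}[geometric Lang conjecture, {\cite[Thm.~14.1]{OAI}}]\label{GL}
A smooth complex projective variety of general type has a non-empty Zariski open subset $U$ such that every closed subvariety meeting $U$ is of general type.
\end{thm}

According to \cite{GHX}, the manuscript \cite{OAI} also contains a geometric height inequality. We do not use it, and we claim no priority for non-uniform statements about a single variety of general type.

\subsection{Main results}

Let $K/k$ be a field extension with $k$ algebraically closed in $K$. It need not be finitely generated.

Following \cite{CFT}, an extension $K_0/k$ is \emph{admissible} if $k$ is the only intermediate field which is the function field of a $k$-variety of general type. Purely transcendental extensions and function fields of abelian varieties are admissible, and so are increasing unions of admissible extensions. We define the \emph{index} of $K/k$ by
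$$
\gamma(K/k)=\inf\{[K:K_0]:\ k\subset K_0\subset K,\ K_0/k \text{ admissible}\}.
$$
A finitely generated extension has finite index. The index of the function field of a curve is at most the gonality of the curve.

A $K$-variety $U$ is a \emph{constant piece} if there exist a smooth, projective, geometrically integral $k$-variety $T$ and an open immersion
$$
\varphi:U\longrightarrow T_K\qquad\text{with}\qquad \varphi(U(K))\subset T(k).
$$
For example, a rational point is a constant piece.

We say that a closed subset $X\subset\PP^N_K$ is \emph{$c$-bounded} if $(X\setminus\Spg(X))(K)$ is covered by at most $c$ locally closed subvarieties of $X$ which are constant pieces, and whose closures are pairwise distinct and of degree at most $c$.

\subsubsection*{The main theorem}

\begin{thm}\label{main}
For all positive integers $n,d,\gamma$ there is a constant $c=c(n,d,\gamma)$ with the following property. Let $K/k$ have index at most $\gamma$, with $k$ algebraically closed in $K$. Then every closed subvariety $X\subset\PP^N_K$ of dimension at most $n$ and degree at most $d$ is $c$-bounded.

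In particular, if every birationally constant closed subvariety of $X$ of positive dimension lies in $\Spg(X)$, then
$$\#(X\setminus\Spg(X))(K)\leq c.$$
\end{thm}

For instance, let $B$ be a complex curve and $t$ a non-constant function on $B$. The theorem applies to the infinite extension $\CC(B)(t^{1/m}:m\geq1)$, whose index is at most $\deg t$. In positive characteristic, uniformity fails already for curves \cite{CUV}.

\begin{cor}\label{cor}
Conjecture \ref{conj} holds for every $X/K/k$ if $\Spa(X)$ is replaced by $\Spg(X)$. When $k$ is algebraically closed, $r$ and the degrees of the $Z_i$ can be bounded by the constant of Theorem \ref{main}.

The two special sets are equal, so that Conjecture \ref{conj} holds as stated, in each of the following cases:
\begin{enumerate}[(1)]
\item $X$ is finite over an abelian variety;
\item $\dim X\leq 2$;
\item $\dim X=3$ and the Kodaira dimension of $X$ is not $0$.
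\end{enumerate}
\end{cor}

Case (1) is a uniform version of \cite[Thm.~1.2]{XY1} and of the theorems of \cite{XY2,Gao}.

\subsubsection*{Hyperbolic varieties}

The next theorem gives the conclusion of \cite[Thm.~1.5]{XY1}, with uniform bounds and with no hypothesis on partial heights.

\begin{thm}\label{hyp}
Let $B$ be a smooth complex projective curve of gonality at most $\gamma$, and put $K=\CC(B)$. Let $X\subset\PP^N_K$ be a closed subvariety of dimension at most $n$ and degree at most $d$. Suppose that some integral model of $X$ over $B$ has a Brody hyperbolic closed fiber.

Then there are complex projective varieties $T_1,\dots,T_r$ and morphisms $\rho_i:T_{i,K}\to X$, each the normalization of its image, such that
$$X(K)=\bigcup_{i=1}^r\rho_i(T_i(\CC)).$$
Both $r$ and the degrees of the images are at most $c(n,d,\gamma)$.
\end{thm}

\subsubsection*{Bounds independent of the gonality}

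In general the constant must depend on $\gamma$ (Example \ref{sharp}). We remove this dependence in two situations.

For a smooth, projective, geometrically connected curve $B$ over $k$, let $\mu(B)$ be its \emph{number of moduli}. This is the least transcendence degree over $\QQ$ of a subfield of $\ol k$ to which $B_{\ol k}$ descends.

\begin{thm}\label{moduli}
For all positive integers $n,d,\delta$ there is a constant $c_1=c_1(n,d,\delta)$ with the following property. If $B$ has genus $g$ and
$$\mu(B)\geq 2g-\delta,$$
then every closed subvariety of $\PP^N_{k(B)}$ of dimension at most $n$ and degree at most $d$ is $c_1$-bounded.
\end{thm}

A very general complex curve of genus $g\geq2$ has $3g-3\geq 2g-1$ moduli. Thus one constant works for all these curves, although their gonality is unbounded. The threshold is sharp: $\delta$ cannot be replaced by any function of $g$ tending to infinity (Example \ref{sharp}).

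For the second situation, define the \emph{height} of a projective hypersurface over $k(B)$ as the degree of the map from $B$ to projective space given by the coefficients of its equation.

\begin{thm}\label{large}
For all positive integers $n,d$ there is a constant $c_0=c_0(n,d)$ with the following property. For every function field $K$ of one variable over an algebraically closed field $k$, there is $H=H(n,d,K)$ such that the following holds.

For every closed subvariety $X\subset\PP^N_K$ of dimension at most $n$ and degree at most $d$, the set $(X\setminus\Spg(X))(K)$ is covered by at most $c_0$ closed subvarieties of $X$. Each of them is of general type, has degree at most $c_0$, and is birational to a hypersurface of degree and height at most $H$.
\end{thm}

So if $X$ has no subvariety of positive dimension of this kind, it has at most $c_0$ rational points outside $\Spg(X)$, and $c_0$ is the same for all $K$.

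\begin{remark}
We do not prove Conjecture \ref{conj} in full. By Corollary \ref{cor} and Lemma \ref{open}, it would suffice to know that $\Spa(Y)=Y$ whenever $Y$ is not of general type. As far as we know, this is open for Calabi--Yau threefolds. Our proofs also give no explicit values for the constants.
\end{remark}

\subsection{Ideas of proofs}

The use of fibered powers to obtain uniformity from Lang's conjectures is due to Caporaso, Harris and Mazur \cite{CHM}. Pacelli \cite{Pac} extended it to curves over extensions of bounded degree, and Abramovich and Voloch \cite{AV} to higher dimensions over number fields. Theorem \ref{large} is modelled on the field-independent bound of \cite{CHM}.

Over a function field, the rational points of a higher-dimensional variety can move in infinite families, and these families must be produced and bounded as well. Our proof of Theorem \ref{main} does this in three steps.

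First, let $Y$ be of general type over any field $K$, with $Y(K)$ Zariski dense. Abramovich \cite{Abr} proved that the space of birational moduli of a family with many marked points is of general type. We fix all the marked points but one at rational points of $Y$. This embeds an open subset of $Y$ into $W_K$, where $W$ is a variety of general type over $\QQ$. By Theorem \ref{GL}, we may assume that all subvarieties of $W$ are of general type.

Second, if $K/k$ is admissible, then $W(K)=W(k)$, so $Y$ contains a dense constant piece. Weil restriction and Maehara's finiteness theorem extend this to every extension of finite index.

Third, since the second step does not require $K/k$ to be finitely generated, it applies to an ultraproduct of counterexamples. This gives the uniform bound. Here we use the observation of \cite[Prop.~5.2]{CFT} that Theorem \ref{GL} makes admissibility stable under ultraproducts.

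Theorems \ref{moduli} and \ref{large} come from two further sources of admissible extensions. The first is a count of the deformations of curves in a variety of general type. The second is the result of the second step itself: it implies that an ultrapower of $k(B)$ is admissible over its subfield of elements of bounded height.

\subsection{Notations and terminology}

A \emph{variety} is an integral separated scheme of finite type over a field. Subvarieties are locally closed. A $K$-variety is \emph{birationally constant} if it is birational to the base change of a $k$-variety. An \emph{integral model} is projective and flat over the base curve.

An $F$-variety $Y$ is \emph{of general type} if a smooth projective model of one (equivalently, every) component of $Y_{\ol F}$ has big canonical class or is a point. A finitely generated extension of $F$ is \emph{of general type} if it is the function field of such a variety.

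The definition of $\Spg(X)$ makes sense for any separated scheme $X$ of finite type over a field. We call $X$ \emph{purely of general type} if $\Spg(X)=\emptyset$. Equivalently, the residue field at every point of $X$ is of general type over the base field.

\section{Varieties of general type}

This section collects the geometric results that we need. Its main point is the embedding in Proposition \ref{embed}.

\subsection{Some preliminary results}

\begin{lem}\label{fields}
Let $M/F$ be a finitely generated extension. All fields below lie in a common overfield.
\begin{enumerate}[(1)]
\item If $M/F$ is of general type and $F'\supset F$, then $F'M/F'$ is of general type.
\item If $M/F$ and $M'/M$ are of general type, then so is $M'/F$.
\item Some finite extension of $M$ is of general type over $F$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from easy addition of Kodaira dimensions, and (2) from Viehweg's additivity theorem over a base of general type. For these formulations see \cite[Cor.~3.2, Lem.~3.3, Lem.~4.3]{CFT}.

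For (3), take a transcendence basis $t_1,\dots,t_s$ of $M/F$ and adjoin the square roots of the $t_i^6-1$ to $M$. The resulting field is obtained from $F$ by successive function fields of curves of genus two, followed by a finite extension. Now apply (2).
\end{proof}

By (1) and (2), a compositum of finitely many extensions of general type is of general type. It follows that being purely of general type is preserved by products. It is also invariant under extension of the base field.

\begin{lem}\label{family}
Let $\CY\to S$ be a dominant morphism of varieties with generic fiber $Y$. There is a dense open $S^\circ\subset S$ such that, for every field-valued point $s$ of $S^\circ$, each irreducible component of $\CY_s$ is of general type if and only if $Y$ is.
\end{lem}

\begin{proof}
After shrinking $S$ and passing to a finite \'etale cover, the components of the generic fiber are geometrically integral. Choose smooth projective models of them. After shrinking again, these extend to smooth projective families whose geometric fibers are birational to the components of the geometric fibers of $\CY$. The plurigenera are constant in these families by \cite{Siu}.
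\end{proof}

\begin{lem}\label{open}
Let $F$ be a field.
\begin{enumerate}[(1)]
\item Every $F$-variety of general type has a dense open subset which is purely of general type.
\item For every separated $F$-scheme $X$ of finite type, $\Spg(X)$ is closed, and none of its irreducible components is of general type.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), we may descend the variety $Y$ and assume that $F$ is a finitely generated subfield of $\CC$. By Theorem \ref{GL}, some non-empty open $U\subset Y_\CC$ is purely of general type. Its image $U_0$ in $Y$ is open. If a closed subvariety $Y'\subset Y$ meets $U_0$, then some component of $Y'_\CC$ meets $U$. Hence $Y'$ is of general type.

For (2), let $Y$ be a component of the closure of $\Spg(X)$. The subvarieties of $Y$ which are not of general type have dense union in $Y$. By (1), $Y$ is not of general type, and so $Y\subset\Spg(X)$.
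\end{proof}

\subsection{Fibered powers}

We use Abramovich's fibered power theorem in its precise form, in which the map $\theta$ is the $m$-pointed birational moduli map.

\begin{thm}[{\cite[Thm.~0.1 and \S3]{Abr}}]\label{FP}
Let $\CY\to S$ be a smooth projective morphism of complex varieties whose fibers are connected, of positive dimension, and of general type. For every sufficiently large $m$, there exist a dense open subset $V$ of the fibered power $\CY^m_S$ and a dominant morphism $\theta:V\to W$ to a variety of general type, with the following property.

If $(y_1,\dots,y_m)$ and $(y'_1,\dots,y'_m)$ are points of $V$ over the same $s\in S$ with the same image under $\theta$, then some birational automorphism of $\CY_s$ is defined at every $y_i$ and sends it to $y'_i$.
\end{thm}

\begin{lem}\label{FP fields}
Let $F$ be finitely generated over $\QQ$, and let $Y$ be a geometrically integral $F$-variety of general type and positive dimension. Put $E_m=F(Y^m)$, and view $E_{m-1}$ as a subfield of $E_m$ by forgetting the last factor. For some $m\geq2$, there is a subfield $M\subset E_m$, of general type over $\QQ$, such that $E_m=E_{m-1}M$.
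\end{lem}

\begin{proof}
We may take $Y$ smooth and projective. Let $k_1\subset\CC$ be the algebraic closure of $\QQ$ in $F$. Spread $Y$ out to a smooth projective family over a geometrically integral $k_1$-variety, and let $\CY\to S$ be its base change to $\CC$. Take $\theta$ as in Theorem \ref{FP} with $m\geq2$, and consider
$$
(\mathrm{pr},\theta):V\longrightarrow\CY_S^{m-1}\times W.
$$
Each $\CY_s$ has finitely many birational automorphisms, so a general $y_1\in\CY_s$ is fixed only by the identity. A point of $V$ with such a first coordinate is alone in its fiber under $(\mathrm{pr},\theta)$. These points are Zariski dense. Hence $(\mathrm{pr},\theta)$ is birational onto its image.

The data $V,W,\theta$ are defined over a finitely generated $\ol\QQ$-algebra. Specialize at a general closed point of its spectrum. Then $W$ remains of general type by Lemma \ref{family}, $\theta$ remains dominant, and $(\mathrm{pr},\theta)$ remains birational onto its image. So we may assume that these data are defined over a finite Galois extension $k_2/k_1$.

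Let $M'\subset k_2E_m$ be the compositum of the $\Gal(k_2/k_1)$-conjugates of $\theta^*k_2(W)$. It is of general type over $k_2$ by Lemma \ref{fields}, and $E_{m-1}M'=k_2E_m$. By Galois descent, $M'=k_2\otimes_{k_1}M$ with $M=M'\cap E_m$. Then $M$ is of general type over $k_1$, hence over $\QQ$. Taking Galois invariants gives $E_{m-1}M=E_m$.
\end{proof}

\begin{pro}\label{embed}
Let $K$ be any field, and let $Y$ be a $K$-variety of general type with $Y(K)$ Zariski dense. Then there exist a dense open $U\subset Y$, an affine $\QQ$-variety $W$ purely of general type, and an immersion $U\to W_K$ over $K$.
\end{pro}

\begin{proof}
Since its rational points are dense, $Y$ is geometrically integral. The case of a point is trivial, so assume $\dim Y>0$. Write $Y=Y_{0,K}$, with $Y_0$ defined over a finitely generated subfield $F$ of $K$. Take $m$ and $M$ as in Lemma \ref{FP fields} for $Y_0$.

By Lemma \ref{open}, $M$ is the function field of an affine $\QQ$-variety $W$ purely of general type. The equality $E_m=E_{m-1}M$ says that the induced map $Y_0^m\dra Y_0^{m-1}\times_F W_F$ is birational onto its image. After base change, we obtain a dense open $O\subset Y^m$ and an immersion
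$$O\longrightarrow Y^{m-1}\times_K W_K$$
over $Y^{m-1}$. The image of $O$ in $Y^{m-1}$ is open, so it contains a $K$-point $a$. Take $U$ to be the fiber of $O$ over $a$.
\end{proof}

\subsection{Constancy}

Let $T$ be a variety over an algebraically closed field. We recall two finiteness theorems.
\begin{enumerate}[(a)]
\item The function field of $T$ has only finitely many subfields of general type over the base field. This is Maehara's theorem \cite{Mae}, completed by \cite{HM}; see also \cite[Thm.~A]{BJR}.
\item There are only finitely many dominant rational maps from $T$ to a given variety of general type \cite{KO}.
\end{enumerate}
In the next two lemmas, $k$ is algebraically closed in $K$, and $T$ is a smooth, projective, geometrically integral $k$-variety.

\begin{lem}\label{rigid}
Let $\psi:T_K\dra Y$ be a dominant rational map to a $K$-variety of general type.
\begin{enumerate}[(1)]
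\item We have $\psi=\rho\circ\pi_K$ for a dominant rational map $\pi:T\dra T'$ over $k$ and a birational map $\rho:T'_K\dra Y$.
\item If $Y$ is the base change of a $k$-variety, then $\psi$ is defined over $k$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $K=k(P)$ for a geometrically integral $k$-variety $P$. After shrinking $P$, we obtain dominant maps $\psi_p:T_{\ol k}\dra Y_p$ to varieties of general type, for $p\in P(\ol k)$.

By (a), the field $\psi_p^*\ol k(Y_p)$ equals a fixed subfield $L\subset\ol k(T)$ for a Zariski dense set of $p$. Let $\pi':T_{\ol k}\dra T''$ correspond to $L$. For these $p$, the image of $(\psi_p,\pi')$ projects birationally onto both $Y_p$ and $T''$. The same therefore holds at the generic point of $P_{\ol k}$. This means that
$$
\ol k\cdot\psi^*K(Y)=KL\qquad\text{inside }(\ol kK)(T).
$$
The left side is stable under $\Gal(\ol kK/K)=\Gal(\ol k/k)$. By linear disjointness, $L=KL\cap\ol k(T)$, so $L$ is stable too. Hence $L=\ol kL_0$ for a subfield $L_0\subset k(T)$. Taking invariants gives $\psi^*K(Y)=KL_0$, which proves (1).

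In case (2), the map $\psi_p$ is the same for a dense set of $p$, by (b). Thus $\psi$ is defined over $\ol k$. It is Galois invariant, so it is defined over $k$.
\end{proof}

\begin{lem}\label{normal}
Let $\rho:T_K\dra Z$ be a birational map to a projective $K$-variety such that $Z_{\ol K}$ has no rational curves. Then there is a birational morphism $T\to T'$ of projective $k$-varieties such that $\rho$ factors as $T_K\to T'_K\to Z$, where the second arrow is the normalization of $Z$.
\end{lem}

\begin{proof}
Since $T$ is smooth, $\rho$ is a morphism \cite[Cor.~1.44]{Deb}. Its Stein factorization is $T_K\to Z'\to Z$, where $Z'$ is the normalization.

Let $A$ be the pull-back of a very ample line bundle on $Z$. It comes from a globally generated line bundle $\mathcal A$ on $T\times P$, for a geometrically integral $k$-variety $P$ with $k(P)\subset K$. Choose a closed point $p\in P$, of degree $e$, and let $A'$ be the norm of $\mathcal A_p$ from $T_{k(p)}$ to $T$.

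Over $\ol k$, the bundle $A'$ is a tensor product of $e$ members of the connected family $\mathcal A$. So $A'$ is globally generated, and $A'_K$ is numerically equivalent to $eA$. Let $T\to T'$ be the first map in the Stein factorization of the morphism defined by $A'$. Then $T_K\to T'_K$ and $T_K\to Z'$ contract the same curves. They coincide by the rigidity lemma \cite[Lem.~1.15]{Deb}.
\end{proof}

\section{Rational points over extensions of finite index}

Throughout this section, $K/k$ has finite index and $k$ is algebraically closed in $K$. We prove Theorem \ref{main} without the bounds, and then compare the two special sets.

\subsection{Rational points}

\begin{thm}\label{cover}
Let $X$ be a separated $K$-scheme of finite type. Let $\Sigma$ be a subset of $(X\setminus\Spg(X))(K)$, with Zariski closure $Z$. Then $\Sigma$ is covered by finitely many constant pieces contained in $Z$, whose closures are pairwise distinct and include all irreducible components of $Z$.
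\end{thm}

As in \cite{XY1}, the essential case is that of a dense set of points.

\begin{thm}\label{dense}
Let $Y$ be a $K$-variety of general type with $Y(K)$ Zariski dense. Then some dense open subset of $Y$ is a constant piece.
\end{thm}

\subsubsection*{Proof of Theorem \ref{cover} from Theorem \ref{dense}}

We fix $K/k$ and use induction on $\dim Z$. Let $Y$ be a component of $Z$. The set $\Sigma\cap Y$ is dense in $Y$, and $Y$ is of general type because it is not contained in $\Spg(X)$. So $Y$ has a dense open constant piece $U_Y$.

The points of $\Sigma$ outside all the $U_Y$ lie in $\bigcup_Y(Y\setminus U_Y)$. This closed set has smaller dimension than $Z$ and contains no component of $Z$. Apply the induction hypothesis to these remaining points.

\subsubsection*{Proof of Theorem \ref{dense}: admissible case}

Assume that $K/k$ is admissible, and take $U\subset W_K$ as in Proposition \ref{embed}. For $w\in W(K)$, the field $\QQ(w)$ generated by its coordinates is of general type over $\QQ$. By Lemma \ref{fields}(1), $k(w)/k$ is of general type, and hence $k(w)=k$. Therefore
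$$U(K)\subset W(K)=W(k).$$

Let $T_0$ be the Zariski closure of this set of $k$-points in $W_k$. Taking the closure of a set of rational points commutes with extension of the base field. So $T_{0,K}$ is the closure of $U$, and $U$ is open in it. The variety $T_0$ has dense rational points, so it is geometrically integral. Replace $U$ by its smooth locus, and let $T$ be a smooth projective compactification of the smooth locus of $T_0$. Then $U$ is a constant piece.

\subsubsection*{Proof of Theorem \ref{dense}: general case}

Choose an admissible $K_0/k$ with $K/K_0$ finite. By Lemma \ref{open}, we may assume that $Y$ is affine and purely of general type. Let $R$ be the Weil restriction of $Y$ from $K$ to $K_0$, so that $R(K_0)=Y(K)$. Over $\ol K$, the scheme $R$ is a product of conjugates of $Y$. Hence $R$ is purely of general type.

Theorem \ref{cover} is already proved for $K_0/k$. It covers $R(K_0)$ by finitely many constant pieces $U_i\subset T_{i,K_0}$. Composing with the canonical morphism $R_K\to Y$, we obtain morphisms $\psi_i:U_{i,K}\to Y$. Every point of $Y(K)$ is of the form $\psi_i(t)$, with $t\in T_i(k)$ lying in $U_{i}$.

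Since $Y(K)$ is dense, at least one $\psi_i$ is dominant, say $\psi_1$. For each dominant $\psi_i$, Lemma \ref{rigid}(1) gives
$$\psi_i=\rho_i\circ\pi_{i,K},\qquad \pi_i:T_i\dra T_i',$$
with $\rho_i$ birational. We take $T_i'$ smooth and projective; it is geometrically integral and of general type. By Lemma \ref{rigid}(2), the maps $\rho_1^{-1}\circ\rho_i$ are defined over $k$. So we may assume that all the pairs $(T_i',\rho_i)$ are equal to a single pair $(T,\rho)$.

Let $U\subset Y$ be a dense open subset which avoids the images of the non-dominant $\psi_i$ and on which $\varphi=\rho^{-1}$ is an open immersion. Let $y\in U(K)$, and write $y=\psi_i(t)$ as above. Then $\psi_i$ is dominant, and $\pi_{i,K}=\varphi\circ\psi_i$ is defined at $t$. The domain of a rational map commutes with extension of the base field, so $\pi_i$ is defined at $t$. Thus $\varphi(y)=\pi_i(t)\in T(k)$. This proves Theorems \ref{dense} and \ref{cover}.

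\subsection{Equality of special sets}

An abelian variety does not dominate a variety of general type of positive dimension. Since $\Spg(X)$ is closed, we always have $\Spa(X)\subset\Spg(X)$.

\begin{lem}\label{equal}
In cases (1), (2) and (3) of Corollary \ref{cor}, we have $\Spa(X)=\Spg(X)$.
\end{lem}

\begin{proof}
Let $Y$ be a component of $\Spg(X)$. It is not of general type by Lemma \ref{open}, and it suffices to show that $\Spa(Y)=Y$. In case (1), this is \cite[Cor.~4.3]{XY1}. In the other cases we may work over $\CC$, since $\Spa$ commutes with base change \cite[Lem.~4.2]{XY1}.

If $Y$ is a curve, it has geometric genus at most one. If $Y$ is a surface, the classification shows that it is dominated by an abelian surface or swept out by curves of geometric genus at most one. For K3 surfaces this is the theorem of Bogomolov and Mumford \cite[Appendix]{MM}.

If $Y$ is a threefold, then $Y=X$ has Kodaira dimension $-\infty$, $1$ or $2$. In the first case it is uniruled \cite{Miy,Mori}. In the other two, the general fibers of its Iitaka fibration are surfaces or curves not of general type, which we have just treated.
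\end{proof}

Qin and Tian \cite{QT} proved that every closed subvariety of a Brody hyperbolic complex projective variety, possibly singular, is of general type.

\begin{lem}\label{empty}
Let $X$ be a projective variety over $\CC(B)$ with an integral model $\CX\to B$ having a Brody hyperbolic closed fiber. Then $\Spg(X)=\emptyset$.
\end{lem}

\begin{proof}
Let $Y\subset X$ be a closed subvariety, with closure $\CY\subset\CX$. The set of $b$ with $\CX_b$ hyperbolic is open in the Euclidean topology \cite[III, Prop.~3.1]{Lang87}. So it meets the Zariski open set which Lemma \ref{family} attaches to $\CY\to B$. For $b$ in the intersection, the components of $\CY_b$ are of general type by \cite{QT}. Hence $Y$ is of general type.
\end{proof}

\section{Uniformity}

We now prove the results stated in the introduction.

A projective variety of dimension at most $n$ and degree at most $d$ spans a linear space of dimension at most $d(n+1)$. It is cut out set-theoretically by forms of degree $d$. So we may fix $N=d(n+1)$ and work with closed subsets of $\PP^N$ cut out by forms of degree $d$. We call them \emph{closed subsets of type $(N,d)$}.

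\subsection{Ultraproducts}

Fix a non-principal ultrafilter on the positive integers. ``Almost all $j$'' means all $j$ in some member of it. Given extensions $K_j/k_j$, let $K^*/k^*$ be their ultraproduct. If each $k_j$ is algebraically closed in $K_j$, then $k^*$ is algebraically closed in $K^*$.

Any finite collection of $K^*$-schemes of finite type and morphisms between them descends to a finitely generated $\QQ$-subalgebra $R\subset K^*$. Choosing representatives of generators of $R$ gives homomorphisms $R\to K_j$ for almost all $j$. A given non-zero element of $R$ has non-zero image for almost all $j$.

In this way each scheme $Y$ in the collection has \emph{specializations} $Y_j$ over $K_j$, and $Y(K^*)$ is the ultraproduct of the sets $Y_j(K_j)$. Every property which spreads out from the generic point of $\Spec R$ to an open subset holds for almost all $j$. Objects defined over $k^*$ specialize to objects defined over $k_j$.

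Let $X_j\subset\PP^N_{K_j}$ be closed subsets of type $(N,d)$. Each is cut out by $\binom{N+d}{d}$ forms of degree $d$. The resulting forms over $K^*$ define a closed subset $X^*\subset\PP^N_{K^*}$ of type $(N,d)$. Put
$$\Sigma_j=(X_j\setminus\Spg(X_j))(K_j),$$
and let $\Sigma^*\subset X^*(K^*)$ be the ultraproduct of the $\Sigma_j$.

\begin{lem}\label{avoid}
The set $\Sigma^*$ does not meet $\Spg(X^*)$.
\end{lem}

\begin{proof}
Let $Y\subset X^*$ be a closed subvariety containing a point $x=(x_j)$ of $\Sigma^*$. For almost all $j$ we have $x_j\in Y_j\subset X_j$. A component of $Y_j$ through $x_j$ is of general type, since $x_j\notin\Spg(X_j)$. By Lemma \ref{family}, $Y$ is of general type.
\end{proof}

\begin{lem}\label{special}
Let $x=(x_j)$ be a finite tuple in $K^*$ such that $k^*(x)/k^*$ is of general type. Then there exist an affine $\QQ$-variety $W$ purely of general type and, for almost all $j$, a point $w_j\in W(\ol K_j)$ with
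$$\ol k_j(w_j)=\ol k_j(x_j).$$
In particular, $k_j(x_j)/k_j$ is of general type for almost all $j$.
\end{lem}

\begin{proof}
Choose a finitely generated subfield $F\subset k^*$ over which the algebraic relations of $x$ over $k^*$ are defined. Then $F(x)/F$ is of general type. By Lemma \ref{fields}(3), $F$ has a finite extension $\QQ(a)$ of general type over $\QQ$. We take the finite tuple $a=(a_j)$ in the ultraproduct of the $\ol k_j$, which is algebraically closed.

By Lemma \ref{fields}(1) and (2), $\QQ(a,x)$ is of general type over $\QQ$. By Lemma \ref{open}, there is a non-zero $f\in\QQ[a,x]$ such that $W=\Spec\QQ[a,x,1/f]$ is purely of general type. Take $w_j=(a_j,x_j)$. The last assertion follows from Lemma \ref{fields}(1).
\end{proof}

For $\gamma=1$, the following is contained in \cite[Prop.~5.2]{CFT}.

\begin{cor}\label{index}
If $\gamma(K_j/k_j)\leq\gamma$ for almost all $j$, then $\gamma(K^*/k^*)\leq\gamma$.
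\end{cor}

\begin{proof}
Choose admissible $K_{0,j}/k_j$ with $[K_j:K_{0,j}]\leq\gamma$. Their ultraproduct $K_0^*$ satisfies $[K^*:K_0^*]\leq\gamma$. Suppose that a finite tuple $x$ in $K_0^*$ generates an extension of $k^*$ of general type. By Lemma \ref{special} and admissibility, $x_j$ has coordinates in $k_j$ for almost all $j$. So $K_0^*/k^*$ is admissible.
\end{proof}

\subsection{The main theorem}

\begin{pro}\label{compact}
Let $\mathcal K$ be a class of extensions $K/k$ with $k$ algebraically closed in $K$. Assume that the ultraproduct of every sequence in $\mathcal K$ has finite index. Then for all $N$ and $d$ there is a constant $c$ such that every closed subset of type $(N,d)$ over a member of $\mathcal K$ is $c$-bounded.
\end{pro}

\begin{proof}
Suppose not. For each $j$, choose $K_j/k_j$ in $\mathcal K$ and a closed subset $X_j$ of type $(N,d)$ over $K_j$ which is not $j$-bounded.

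By Lemma \ref{avoid}, Theorem \ref{cover} applies to $\Sigma^*$ and the extension $K^*/k^*$. So $\Sigma^*$ is covered by constant pieces $U_1,\dots,U_r\subset X^*$ with distinct closures. Let $\varphi_i:U_i\to T_{i,K^*}$ be the corresponding open immersions.

Specialize these data. For almost all $j$, the following hold:
\begin{enumerate}[(1)]
\item $T_{i,j}$ is smooth, projective and geometrically integral over $k_j$, and $\varphi_{i,j}$ is an open immersion;
\item the $U_{i,j}$ are subvarieties of $X_j$ whose closures are distinct and have the same degrees as the closures of the $U_i$;
\item the $U_{i,j}$ cover $\Sigma_j$;
\item $\varphi_{i,j}(U_{i,j}(K_j))\subset T_{i,j}(k_j)$.
\end{enumerate}
Properties (1) and (2) follow by spreading out. If (3) failed for almost all $j$, a choice of uncovered points would define a point of $\Sigma^*$ outside all the $U_i$. If (4) failed for some $i$ and almost all $j$, we would likewise get a point of $U_i(K^*)$ whose image is not in $T_i(k^*)$.

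Hence there is one constant $c$ such that $X_j$ is $c$-bounded for almost all $j$. Taking such a $j\geq c$ gives a contradiction.
\end{proof}

\subsubsection*{Proof of Theorem \ref{main}}

By Corollary \ref{index}, Proposition \ref{compact} applies to the class of extensions of index at most $\gamma$. This proves the first assertion, and it does so for all closed subsets of type $(N,d)$. Under the hypothesis of the second assertion, every constant piece which meets $X\setminus\Spg(X)$ is a single point.

\subsubsection*{Proofs of Corollary \ref{cor} and Theorem \ref{hyp}}

Apply Theorem \ref{cover} to $\Sigma=(X\setminus\Spg(X))(K)$. Let $Z_i$ be the closure of the piece $U_i$, and put $\rho_i=\varphi_i^{-1}$. This gives the main assertion of Conjecture \ref{conj} for $\Spg(X)$.

If $X_{\ol K}$ has no rational curves, replace $T_i$ by the variety $T_i'$ of Lemma \ref{normal}. The image of $T_i'(k)$ in $Z_i(K)$ contains the image of $T_i(k)$, so the last assertion of the conjecture follows.

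Now let $k$ be algebraically closed. Use instead the pieces of Theorem \ref{main}, and discard those which do not meet $\Sigma$. For each remaining piece, $U_i\setminus\Spg(X)$ is a non-empty open subset of $T_{i,K}$, and $T_i(k)$ is dense in $T_{i,K}$. So $\Sigma\cap U_i$ is dense in $Z_i$. Hence the union of the $Z_i$ is exactly the closure of $\Sigma$, and we obtain the stated bounds. Lemma \ref{equal} completes the proof of Corollary \ref{cor}.

In Theorem \ref{hyp}, we have $\Spg(X)=\emptyset$ by Lemma \ref{empty}. In particular, $X_{\ol K}$ has no rational curves. The theorem is therefore a case of Corollary \ref{cor}.

\subsection{Curves with many moduli}

Here we prove Theorem \ref{moduli}. We need a count of deformations, by the normal sheaf method of Arbarello and Cornalba \cite{AC}.

\begin{lem}\label{count}
Let $W$ be an affine $\QQ$-variety purely of general type, and let $k$ be algebraically closed. Let $C$ be the smooth projective model of a closed curve $\Gamma\subset W_k$, and let $q$ be its genus. Then $\mu(C)\leq q+\dim W$.
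\end{lem}

\begin{proof}
Let $F\subset k$ be the smallest field of definition of $\Gamma$ containing $\ol\QQ$, and write $F=\ol\QQ(P)$ with $P$ smooth. Since $C$ descends to $F$, we have $\mu(C)\leq\dim P$. Spread $\Gamma$ out to a family of curves $\Gamma_p$ in $W_{\ol\QQ}$. By the minimality of $F$, we may shrink $P$ so that these curves are pairwise distinct. From now on we work over $\CC$.

Let $V$ be a smooth projective model of the variety swept out by the $\Gamma_p$. It is of general type, and $\dim V\leq\dim W$. After shrinking $P$, we have a smooth proper family $\mathcal C\to P$ of curves of genus $q$ and a dominant morphism $f:\mathcal C\to V$. The maps $f_p:C_p\to V$ are birational onto pairwise distinct curves.

For general $p$, let $\CN$ be the quotient of $f_p^*T_V/T_{C_p}$ by its torsion. This is a vector bundle of rank $\dim V-1$. The curves $f_p(C_p)$ sweep out $V$ and a multiple of $K_V$ is effective, so
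$$
\deg\CN\leq 2q-2-\deg f_p^*K_V\leq 2q-2.
$$

The differential of $f$ induces a map $T_pP\to H^0(C_p,\CN)$. Its image generates $\CN$ generically, because $f$ is dominant. We claim that the map is injective for general $p$. Otherwise, some non-zero local holomorphic vector field $\xi$ on $P$ lies in its kernel. Near a general point of $\mathcal C$, the field $\xi$ lifts to a vector field annihilated by $df$. The flow of this lift preserves $f$. So the curves $f_p(C_p)$ along a short trajectory of $\xi$ share an open piece, and hence coincide. This is a contradiction.

Finally, every generically generated vector bundle $E$ on $C_p$ of degree at most $2q-2$ satisfies
$$h^0(E)\leq \tfrac12\deg E+\operatorname{rank}E.$$
Indeed, let $L\subset E$ be the line subbundle generated by a non-zero section. Both $L$ and $E/L$ are generically generated, so their degrees lie between $0$ and $2q-2$. Apply Clifford's theorem to $L$ and induction on the rank to $E/L$.

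Taking $E=\CN$, we obtain $\dim P\leq h^0(\CN)\leq q+\dim V-2$.
\end{proof}

\subsubsection*{Proof of Theorem \ref{moduli}}

Let $K_j=k_j(B_j)$, where $B_j$ has genus $g_j$ and $\mu(B_j)\geq 2g_j-\delta$. By Proposition \ref{compact}, it suffices to show that $K^*/k^*$ has finite index. This is clear if it is admissible.

Otherwise, some finite tuple $x$ in $K^*$ generates a non-trivial extension of $k^*$ of general type. Take $W$ as in Lemma \ref{special}. For almost all $j$, the field $k_j(x_j)$ is the function field of a smooth projective curve $C_j$ of genus $q_j\geq2$. Over $\ol k_j$, this curve is birational to a curve in $W_{\ol k_j}$.

Let $e_j$ be the degree of $B_j\to C_j$, and put $D_j=e_j(2q_j-2)$. The covering has at most $2g_j-2-D_j$ branch points. It descends to any algebraically closed field over which $C_j$ and these points are defined. Lemma \ref{count} therefore gives
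$$
2g_j-\delta\leq\mu(B_j)\leq (q_j+\dim W)+(2g_j-2-D_j).
$$
Since $q_j-2\leq D_j/2$, it follows that $D_j\leq 2(\delta+\dim W)$.

A quotient of two regular differentials on $C_j$ gives a non-constant function $t_j$ with $[K_j:k_j(t_j)]\leq D_j$. So $\gamma(K_j/k_j)\leq 2(\delta+\dim W)$ for almost all $j$. Corollary \ref{index} finishes the proof.

\begin{example}\label{sharp}
Fix a non-isotrivial smooth plane quartic $X$ over $\CC(t)$. Over any finite extension, its only constant pieces are points. Given $m$, choose a finite extension $\CC(B_0)$, of genus $g_0\geq2$, over which $X$ has more than $m$ points. This already shows that the constant in Theorem \ref{main} must depend on $\gamma$.

Let $F_0$ be a countable field of definition of $B_0$. Let $B\to B_0$ be a double cover branched at $2b$ points which are algebraically independent over $F_0$. Its genus is $g=2g_0-1+b$. There are only finitely many non-constant maps $B\to B_0$. So if $B$ descends to $F$, the branch points are algebraic over $FF_0$. Hence
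$$\mu(B)\geq 2b=2g-(4g_0-2).$$
Let $\eta(g)$ be any function tending to infinity. For large $b$ we have $\mu(B)\geq 2g-\eta(g)$, while $X$ is not $m$-bounded over $\CC(B)$. Thus Theorem \ref{moduli} fails if $\delta$ is replaced by $\eta(g)$.
\end{example}

\subsection{A bound independent of the function field}

It remains to prove Theorem \ref{large}. Let $K=k(B)$ with $k$ algebraically closed. Take $K_j=K$ and $k_j=k$ for all $j$, and put
$$L=Kk^*\subset K^*.$$
An element of $L$ is a rational expression in finitely many elements of $K$, with coefficients in $k^*$. It is therefore represented by a sequence of functions on $B$ of bounded degree.

\begin{pro}\label{relative}
The extension $K^*/L$ is admissible.
\end{pro}

\begin{proof}
Let $x$ be a finite tuple in $K^*$ with $L(x)/L$ of general type. Choose a finite tuple $a$ in $k^*$ such that the algebraic relations of $x$ over $L$ are defined over $K(a)$. Then $K(a,x)/K(a)$ is of general type.

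The field $k^*$ is algebraically closed. By Lemma \ref{fields}(3), we may enlarge $a$ so that $k(a)/k$ is also of general type. By Lemma \ref{fields}(1) and (2), $K(a,x)/K$ is then of general type.

Let $Y=\Spec K[a,x]$. For every dense open $U\subset Y$, we have $(a_j,x_j)\in U(K)$ for almost all $j$. In particular, $Y(K)$ is Zariski dense. By Theorem \ref{dense}, we can choose $U$ to be a constant piece, with open immersion $\varphi:U\to T_K$. Then $\varphi(a_j,x_j)\in T(k)$ for almost all $j$, so $\varphi(a,x)\in T(k^*)$. Since $\varphi^{-1}$ is defined over $K$, the coordinates of $x$ lie in $L$.
\end{proof}

\subsubsection*{Proof of Theorem \ref{large}}

Let $c_0$ be the constant of Proposition \ref{compact} for closed subsets of type $(N,d)$ and the class of all admissible extensions. It does not depend on $K$. Suppose that, for every $j$, some variety $X_j$ over $K$ violates the conclusion with $H=j$.

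By Proposition \ref{relative}, $X^*$ is $c_0$-bounded with respect to the extension $K^*/L$. By Lemma \ref{avoid}, $\Sigma^*$ is thus covered by at most $c_0$ closed subvarieties $Z_i\subset X^*$ of degree at most $c_0$, each birational to the base change of a geometrically integral $L$-variety. Each of these $L$-varieties is birational to a projective hypersurface $G_i$ over $L$.

Specialize as in the proof of Proposition \ref{compact}. For almost all $j$, the varieties $Z_{i,j}\subset X_j$ cover $\Sigma_j$, have degree at most $c_0$, and are birational to the hypersurfaces $G_{i,j}$. Discard those which do not meet $\Sigma_j$; the others are of general type.

The coefficients of $G_i$ lie in $L$, so the degrees and heights of the $G_{i,j}$ are bounded independently of $j$. For large $j$, this contradicts the choice of $X_j$.

\begin{thebibliography}{CHM97}

\bibitem[Abr97]{Abr} D. Abramovich, \emph{A high fibered power of a family of varieties of general type dominates a variety of general type}, Invent. Math. 128 (1997), 481--494.

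\bibitem[AV96]{AV} D. Abramovich and J. F. Voloch, \emph{Lang's conjectures, fibered powers, and uniformity}, New York J. Math. 2 (1996), 20--34.

\bibitem[AC81]{AC} E. Arbarello and M. Cornalba, \emph{Su una congettura di Petri}, Comment. Math. Helv. 56 (1981), 1--38.

\bibitem[BJ24]{BJ} F. Bartsch and A. Javanpeykar, \emph{Parshin's method and the geometric Bombieri--Lang conjecture}, arXiv:2407.10706.

\bibitem[BJR26]{BJR} F. Bartsch, A. Javanpeykar and E. Rousseau, \emph{The theorem of Maehara--Severi for maps of general type}, arXiv:2602.02314.

\bibitem[CHM97]{CHM} L. Caporaso, J. Harris and B. Mazur, \emph{Uniformity of rational points}, J. Amer. Math. Soc. 10 (1997), 1--35.

\bibitem[CFT$^+$26]{CFT} G. Conant, J. Freitag, C. Terry, C.-M. Tran, E. Walsberg and J. Ye, \emph{A new stable field}, arXiv:2612.31953.

\bibitem[CUV12]{CUV} R. Concei\c c\~ao, D. Ulmer and J. F. Voloch, \emph{Unboundedness of the number of rational points on curves over function fields}, New York J. Math. 18 (2012), 291--293.

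\bibitem[Deb01]{Deb} O. Debarre, \emph{Higher-dimensional algebraic geometry}, Springer, 2001.

\bibitem[Gao25]{Gao} G. Gao, \emph{A counting argument for the geometric Bombieri--Lang conjecture on ramified covers of abelian varieties}, arXiv:2511.17010.

\bibitem[GHX26]{GHX} B. Guo, L. Hou and S.-Y. Xie, \emph{Entire curves on surfaces of log general type}, arXiv:2612.24584.

\bibitem[HM06]{HM} C. Hacon and J. McKernan, \emph{Boundedness of pluricanonical maps of varieties of general type}, Invent. Math. 166 (2006), 1--25.

\bibitem[KO75]{KO} S. Kobayashi and T. Ochiai, \emph{Meromorphic mappings onto compact complex spaces of general type}, Invent. Math. 31 (1975), 7--16.

\bibitem[Lan74]{Lang74} S. Lang, \emph{Higher dimensional diophantine problems}, Bull. Amer. Math. Soc. 80 (1974), 779--787.

\bibitem[Lan87]{Lang87} S. Lang, \emph{Introduction to complex hyperbolic spaces}, Springer, 1987.

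\bibitem[Mae83]{Mae} K. Maehara, \emph{A finiteness property of varieties of general type}, Math. Ann. 262 (1983), 101--123.

\bibitem[Miy88]{Miy} Y. Miyaoka, \emph{On the Kodaira dimension of minimal threefolds}, Math. Ann. 281 (1988), 325--332.

\bibitem[Mor88]{Mori} S. Mori, \emph{Flip theorem and the existence of minimal models for 3-folds}, J. Amer. Math. Soc. 1 (1988), 117--253.

\bibitem[MM83]{MM} S. Mori and S. Mukai, \emph{The uniruledness of the moduli space of curves of genus 11}, Lecture Notes in Math. 1016, Springer, 1983, 334--353.

\bibitem[Nog85]{Nog85} J. Noguchi, \emph{Hyperbolic fibre spaces and Mordell's conjecture over function fields}, Publ. Res. Inst. Math. Sci. 21 (1985), 27--46.

\bibitem[Nog92]{Nog92} J. Noguchi, \emph{Meromorphic mappings into compact hyperbolic complex spaces and geometric Diophantine problems}, Internat. J. Math. 3 (1992), 277--289.

\bibitem[Ope26]{OAI} OpenAI, manuscript on Vojta's conjecture, 2026. Theorem 14.1 is quoted here from \cite[Thm.~3.4]{CFT}, where the manuscript is reference 23.

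\bibitem[Pac97]{Pac} P. Pacelli, \emph{Uniform boundedness for rational points}, Duke Math. J. 88 (1997), 77--102.

\bibitem[QT26]{QT} X. Qin and Y. Tian, \emph{Brody hyperbolicity, canonical ampleness, and subvarieties of general type}, arXiv:2611.41453.

\bibitem[Siu02]{Siu} Y.-T. Siu, \emph{Extension of twisted pluricanonical sections with plurisubharmonic weight and invariance of semipositively twisted plurigenera for manifolds not necessarily of general type}, Complex geometry (G\"ottingen, 2000), Springer, 2002, 223--277.

\bibitem[XY23a]{XY1} J. Xie and X. Yuan, \emph{Partial heights, entire curves, and the geometric Bombieri--Lang conjecture}, arXiv preprint, May 2023.

\bibitem[XY23b]{XY2} J. Xie and X. Yuan, \emph{The geometric Bombieri--Lang conjecture for ramified covers of abelian varieties}, arXiv:2308.08117.

\end{thebibliography}

\end{document}
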